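\documentclass{amsart}
\usepackage{amsmath,amssymb}
\usepackage[hidelinks]{hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\F}{\mathcal F}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\SO}{\mathrm{SO}}
\newcommand{\dec}{\mathrm{dec}}
\DeclareMathOperator{\Hom}{Hom}

\title{Foliated spheres with prescribed secondary numbers}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that, in every codimension $q$, all secondary characteristic classes of degree $2q+1$ vary independently on the sphere: the secondary numbers map $\pi_{2q+1}(F\Gamma_q)$ onto $\R^{p(q+1)-1}$, where $p$ is the partition function. The corresponding map is also onto in degree $2q+4$ when $q\ge3$.

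This strengthens McMillan's theorem on foliation surgeries to the sphere. In dimension $2q+1$, every Haefliger structure on a closed oriented manifold has the secondary numbers of a framed structure on the sphere, with no hypothesis on the tangent or normal bundle. For framed structures the same holds in dimension $2q+4$ when $q\ge3$, and the surgery theorem itself extends to dimension $2q+3$.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

\subsection{Surgeries to the sphere}
McMillan \cite{McM} has extended surgery to manifolds carrying a Haefliger structure. His main theorem starts from a framed codimension-$q$ structure on a stably trivial closed manifold of dimension $n\le 2q+2$, and surgers it to a structure on $S^n$ with the same characteristic numbers. The central case is $n=2q+1$, where the secondary classes first appear. He applies the theorem there to produce spheres with arbitrary Godbillon--Vey number, after modifying Thurston's examples to meet the framing hypothesis.

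For secondary numbers, we remove both bundle hypotheses in that dimension. We also go past the bound $2q+2$.

\begin{theorem}\label{thm:main}
Let $\F$ be a codimension-$q$ Haefliger structure on a closed oriented manifold $M$ of dimension $n\ge1$.
\begin{enumerate}
\item If $n=2q+1$, then some framed Haefliger structure on $S^n$ has the same secondary numbers as $\F$. Neither $TM$ nor the normal bundle of $\F$ is restricted.
\item If $n=2q+4$, $q\ge3$, and $\F$ is framed, then the same conclusion holds, again for every $M$.
\item If $n\le 2q+3$, $\F$ is framed, and $M$ is stably trivial, then a finite sequence of framed foliation surgeries takes $(M,\F)$ to a structure on $S^n$. All characteristic numbers are preserved.
\end{enumerate}
\end{theorem}

Part (3) is a short bordism argument. Parts (1) and (2) concern the secondary classes only, and do not assert that the sphere is reached by surgery. They follow from a complete determination of the secondary numbers that can occur.

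\subsection{Independent variation of all classes}
Let $F\Gamma_q$ classify framed Haefliger structures, and let $W_q$ be the truncated Weil algebra, whose cohomology supplies the secondary classes. Write $p(n)$ for the number of partitions of $n$.

\begin{theorem}\label{thm:onto}
For every $q\ge1$, evaluation of secondary classes is a surjection
\[ \pi_{2q+1}(F\Gamma_q)\longrightarrow \Hom\big(H^{2q+1}(W_q),\R\big)\cong\R^{p(q+1)-1}. \]
For $q\ge3$, it is also a surjection
\[ \pi_{2q+4}(F\Gamma_q)\longrightarrow \Hom\big(H^{2q+4}(W_q),\R\big)\cong\R^{p(q)}. \]
\end{theorem}

The targets are as large as they can be. Theorem \ref{thm:tails} gives a further family of independently varying classes on spheres of higher dimension.

\subsection{Blocks}
A product of two foliated manifolds of dimensions $2q_i+1$ has no secondary numbers. We therefore work one dimension up, with foliations of codimension $n$ on $2n$-manifolds that are tangent to the boundary. We call these \emph{blocks}. Their characteristic numbers are the secondary numbers of their boundaries, and they are multiplicative under products.

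Theorem \ref{thm:onto} then becomes a problem of generating an ideal in the dual of the ring of symmetric functions. A single fiber integral, computed in Section \ref{sec:twist}, supplies all but two of the generators. One of these two comes from Thurston's variation in codimension one. The other is constructed in Section \ref{sec:two} from hyperbolic cone manifolds.

\subsection{Previous results}
The case $q=1$ of Theorem \ref{thm:onto} is Thurston's \cite{Th72}. For $q=2$, independent variation of the two classes of degree $5$ is due to Rasmussen \cite{Ras}. For general $q$, Thurston showed that the Godbillon--Vey class varies \cite{Miz}, and Heitsch \cite{Hei} showed by a residue calculation that certain larger families vary independently.

The closest earlier work is Hurder's \cite{Hu81,Hu85}, which realizes these families on spheres. His survey \cite{Hu23} records surjections onto $\R^{v_q}$ for a sequence $v_q$ tending to infinity, and reports that the situation is essentially unchanged since the 1980s. Fuks \cite{Fuk} announced general non-triviality and variation theorems for secondary classes, but we know of no complete proof of them. To our knowledge, Theorem \ref{thm:onto} is new for every $q\ge3$.

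Several ingredients are borrowed. The action on the disk in Section \ref{sec:twist}, and the idea of twisting it by a commuting flow, are Thurston's; see \cite{Miz} and \cite[\S6]{McM}. Computing secondary numbers as integrals over a bounding manifold is the viewpoint of \cite{Hei}. The gluing in Section \ref{sec:two} is modelled on \cite{Th72}. The use of the Hurewicz theorem and of changes of framing follows \cite{Hu81,Hu85}. The new steps are the multiplicative use of blocks and the determination of the ideal that they generate.

A higher connectivity for $F\Gamma_q$ than the classical one was claimed in the preprint \cite{Mei}. The later survey \cite{Hu23} still treats that question as open, and we use only the classical bound.

\section{Basic Notions}

\subsection{Haefliger structures}
All structures are of class $C^\infty$. Unlike \cite{McM}, we reserve the word \emph{foliation} for regular foliations. A Haefliger structure is \emph{framed} if its normal bundle is trivialized. The classifying space $F\Gamma_q$ is the homotopy fiber of $B\Gamma_q^+\to B\SO(q)$.

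\begin{theorem}[Mather, Thurston \cite{Th74}]\label{thm:MT}
The space $F\Gamma_q$ is $(q+1)$-connected, and the group of compactly supported diffeomorphisms of $\R$ is perfect.
\end{theorem}

A \emph{framed foliation surgery} is a surgery together with a framed Haefliger structure on its trace. This is the framed form of the lax surgeries of \cite{McM}. It preserves the characteristic numbers of all classes in $H^*(F\Gamma_q;\R)$.

\subsection{Secondary classes}
Let $\Lambda=\R[c_1,c_2,\dots]$, with $c_i$ of \emph{weight} $i$, and let $\Lambda_n$ be its part of weight $n$. We identify $c_i$ with the $i$th elementary symmetric function. For a connection $\nabla$ with curvature $\Omega$, set $\sum c_i(\nabla)=\det(1+\Omega)$. Factors of $2\pi$ play no role and are omitted.

Suppose that a vector bundle is flat along the leaves of a codimension-$q$ foliation. A connection extending this partial connection is \emph{adapted}; on the normal bundle it is a \emph{Bott connection}. Its curvature lies in the ideal generated by the conormal forms. Hence $\varphi(\nabla)=0$ whenever $\varphi$ has weight greater than $q$. This is Bott's vanishing theorem \cite{Bo72}.

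The algebra $W_q$ is the tensor product of the exterior algebra on $y_1,\dots,y_q$ with $\R[c_1,\dots,c_q]/(\text{weight}>q)$. Here $\deg y_i=2i-1$ and $dy_i=c_i$. The subalgebra $WO_q$ uses only the $y_i$ with $i$ odd. Bott connections and their transgression forms define maps \cite{BH}
\[ H^*(W_q)\to H^*(F\Gamma_q;\R),\qquad H^*(WO_q)\to H^*(B\Gamma_q;\R). \]
The \emph{secondary numbers} of a structure on a closed oriented manifold of dimension greater than $2q$ are the integrals of these classes. We use $W_q$ if the structure is framed, and $WO_q$ otherwise.

For $J=(j_1\le\dots\le j_l)$ write $c_J=c_{j_1}\cdots c_{j_l}$ and $|J|=\sum j_k$. In positive degrees, $H^*(W_q)$ has the \emph{Vey basis} \cite{God}
\[ y_{i_1}\cdots y_{i_s}c_J,\qquad i_1<\dots<i_s\le q,\quad |J|\le q,\quad i_1+|J|\ge q+1,\quad i_1\le j_1 . \]
Let $\Lambda^{\dec}_n$ be the span of the monomials of weight $n$ other than $c_n$. Then $y_ic_J\mapsto c_ic_J$ identifies $H^{2q+1}(W_q)$ with $\Lambda_{q+1}^{\dec}$, which has dimension $p(q+1)-1$. The Vey basis of $H^{2q+1}(WO_q)$ corresponds to those monomials that contain some $c_i$ with $i$ odd. In particular,
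\begin{equation}\label{eq:WO}
H^{2q+1}(WO_q)\to H^{2q+1}(W_q)\quad\text{is injective.}
\end{equation}

\subsection{Secondary numbers without a framing}
Call a foliation \emph{admissible} if it is transversely oriented and the real Pontryagin classes of its normal bundle vanish. Then $\varphi(\nabla)$ is exact for every $\varphi$ of positive weight.

Let $Y$ be a closed oriented $(2q+1)$-manifold with an admissible codimension-$q$ foliation and a Bott connection $\nabla$. For $\varphi_1,\varphi_2$ of positive weights adding to $q+1$, put
\begin{equation}\label{eq:sigma}
\sigma_Y(\varphi_1\varphi_2)=\int_Y\eta\wedge\varphi_2(\nabla),\qquad d\eta=\varphi_1(\nabla).
\end{equation}
As $\varphi_2(\nabla)$ is exact, the choice of $\eta$ does not matter. Integration by parts shows that the factorization does not matter either. Two Bott connections interpolate to a Bott connection for the pulled back foliation of $[0,1]\times Y$, where $\varphi_1\varphi_2$ vanishes. So Stokes' theorem gives independence of $\nabla$.

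We extend $\sigma_Y$ to a linear functional on $\Lambda_{q+1}$ by setting $\sigma_Y(c_{q+1})=0$. If $Y$ is framed, then $\sigma_Y$ lists its secondary numbers. The Godbillon--Vey number is $GV(Y)=\sigma_Y(c_1^{q+1})$.

\subsection{The dual algebra}
The Whitney sum formula gives $\Lambda$ the coproduct $\Delta c_n=\sum c_i\otimes c_{n-i}$. We write $\Delta\varphi=\sum\varphi'\otimes\varphi''$. The graded dual $\Lambda^*$ is then a commutative algebra, with $(f_1f_2)(\varphi)=\sum f_1(\varphi')f_2(\varphi'')$. Define $\beta_k,\gamma_k\in\Lambda_k^*$ by
\[ \beta_k(\varphi)=\varphi(1,0,0,\dots),\qquad \gamma_k(\varphi)=\varphi(1,1,0,\dots). \]
Then $\Lambda^*=\R[\beta_1,\beta_2,\dots]$, and the monomials in the $\beta_k$ form the basis dual to the monomial symmetric functions \cite[I.4]{Mac}. Under this duality $\beta_1^n$ corresponds to $c_n$. Moreover $\gamma_k=\sum_{i+j=k}\beta_i\beta_j$, with $\beta_0=1$. Therefore
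\begin{equation}\label{eq:ideal}
\Lambda^*=\R[\beta_1,\beta_2,\gamma_3,\gamma_4,\dots],\qquad
\mathcal I:=(\beta_2,\beta_3,\dots)=(\beta_2,\gamma_3,\gamma_4,\dots).
\end{equation}
The part $\mathcal I_n$ of this ideal is the annihilator of $c_n$, so restriction identifies it with the dual of $\Lambda_n^{\dec}$.

\section{Blocks}\label{sec:blocks}

\subsection{Definition of blocks}
\begin{definition}
A \emph{block of weight $n$} is a compact oriented $2n$-manifold $X$ with an admissible codimension-$n$ foliation of the following kind. On some collar $(-1,0]\times\partial X$, the leaves are the sets $\{u\}\times L$, where $L$ is a leaf of a codimension-$(n-1)$ foliation of $\partial X$. The \emph{functional} of $X$ is
\[ f_X\in\Lambda_n^*,\qquad f_X(\varphi)=\int_X\varphi(\nabla), \]
where $\nabla$ is a Bott connection.
\end{definition}

The normal bundle of $X$ restricts on the boundary to $\nu_{\partial X}\oplus\R$, so $\partial X$ is admissible.

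\begin{lemma}\label{lem:stokes}
The functional $f_X$ does not depend on $\nabla$, and it agrees with $\sigma_{\partial X}$ on $\Lambda_n^{\dec}$.
\end{lemma}
\begin{proof}
Interpolate two Bott connections over $[0,1]\times X$. On $[0,1]\times\partial X$ the resulting connection is adapted to a foliation of codimension $n-1$, so its forms of weight $n$ vanish there. Stokes' theorem gives the first claim.

For the second, choose $\nabla$ to be, on the collar, the pullback of a Bott connection of $\partial X$ plus a trivial summand. Write $\varphi_1(\nabla)=d\eta$ on $X$, and apply Stokes' theorem to $\eta\wedge\varphi_2(\nabla)$.
\end{proof}

\subsection{Products and cylinders}
\begin{lemma}\label{lem:product}
If $X_1$ and $X_2$ are blocks, then $X_1\times X_2$, with its corner rounded, is a block with functional $f_{X_1}f_{X_2}$.
\end{lemma}
\begin{proof}
The product foliation is admissible. Round the corner along a curve in the square of collar coordinates $(u_1,u_2)$. The new boundary is a union of leaves. It has a transverse vector field that is a combination of $\partial_{u_1}$ and $\partial_{u_2}$, with coefficients depending only on $(u_1,u_2)$. The flow of this field takes leaves to leaves and provides the required collar.

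Use $\nabla=\nabla_1\oplus\nabla_2$, with each $\nabla_i$ pulled back from $\partial X_i$ on the collar. On the discarded region, $\varphi(\nabla)$ is pulled back from $\partial X_1\times\partial X_2$, and so vanishes by dimension. The integral can therefore be taken over all of $X_1\times X_2$, where $\varphi(\nabla)=\sum\varphi'(\nabla_1)\wedge\varphi''(\nabla_2)$.
\end{proof}

\begin{definition}
A \emph{path of blocks} is a collection of blocks $X_t$, indexed by an interval, which have the same underlying oriented manifold and isomorphic normal bundles, and for which $t\mapsto f_{X_t}$ is smooth. Let $\mathcal R\subset\Lambda^*$ be the real span of the functionals of all blocks. Let $\mathcal D\subset\mathcal R$ be the real span of the differences $f_{X_t}-f_{X_{t'}}$ along all paths.
\end{definition}

The product of a path with a fixed block is a path. So Lemma \ref{lem:product} shows that \emph{$\mathcal R$ is an algebra and $\mathcal D$ is an ideal of $\mathcal R$.}

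\begin{lemma}\label{lem:cyl}
Let $Y_t$ be a smooth family of admissible codimension-$q$ foliations of a closed oriented $(2q+1)$-manifold $Y$. Then $\sigma_{Y_t}-\sigma_{Y_{t_0}}$ is the functional of a block structure on $[0,1]\times Y$, and it belongs to $\mathcal D$.
\end{lemma}
\begin{proof}
Choose a smooth function $t(u)$ running from $t_0$ to $t$ and constant near the ends. Foliate each slice $\{u\}\times Y$ by $Y_{t(u)}$. This gives a block, which we call a \emph{cylinder}. Lemma \ref{lem:stokes} computes its functional on $\Lambda^{\dec}_{q+1}$.

The normal bundle has a leafwise flat subbundle of rank $q$ whose quotient is trivialized by $du$. For a Bott connection that preserves this subbundle and is trivial on the quotient, $c_{q+1}$ vanishes. This proves the formula. The cylinders can be chosen to depend smoothly on $t$, so they form a path.
\end{proof}

\subsection{From blocks to spheres}
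\begin{proposition}\label{prop:sphere}
For every $f\in\mathcal D_{q+1}$, the restriction of $f$ to $\Lambda_{q+1}^{\dec}$ is the list of secondary numbers of an element of $\pi_{2q+1}(F\Gamma_q)$.
\end{proposition}
\begin{proof}
Let $A$ be the subgroup of $(\Lambda^{\dec}_{q+1})^*$ realized by $\pi_{2q+1}(F\Gamma_q)$. Fix a path of blocks $X_t$ of weight $q+1$. We first find an integer $N>0$, independent of $t$, such that $N\sigma_{\partial X_t}\in A$.

Write $Y=\partial X_t$, with normal bundle $\nu$, and let $\pi\colon Z\to Y$ be the oriented frame bundle of $\nu\oplus\R$. The rational Pontryagin and Euler classes of $\nu\oplus\R$ vanish. So the generators of $H^*(\SO(q+1);\mathbb Q)$ extend over $Z$, and by the Leray--Hirsch theorem some $z\in H_{2q+1}(Z;\mathbb Z)$ projects to $N_1[Y]$ with $N_1>0$. The integer $N_1$ can be chosen to depend only on the bundle $\nu\oplus\R$, and hence not on $t$.

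Let $E$ be the homotopy fiber of $B\Gamma_q^+\to B\SO(q+1)$. It classifies structures with a trivialization of $\nu\oplus\R$. Such a trivialization is enough to define the transgression forms $y_i$. So the classes $y_ic_J$ are defined on $E$, and they restrict to the usual classes on $F\Gamma_q$.

The pulled back foliation of $Z$ is classified by a map $Z\to E$. If $d\eta=c_i(\nabla)$ on $Y$, then $y_i-\pi^*\eta$ is closed, while $c_J(\nabla)$ is exact. Hence $y_ic_J$ takes the value $N_1\sigma_Y(c_ic_J)$ on $z$.

There is a fibration $F\Gamma_q\to E\to S^q$, with Wang sequence
\[ H_{2q+1}(F\Gamma_q)\to H_{2q+1}(E)\to H_{q+1}(F\Gamma_q). \]
The last group is zero by Theorem \ref{thm:MT}. So the image of $z$ lifts to $H_{2q+1}(F\Gamma_q)$.

By Theorem \ref{thm:MT} and the Freudenthal theorem,
\begin{equation}\label{eq:Freud}
\pi_n(F\Gamma_q)\to\pi_n^s(F\Gamma_q)\quad\text{is onto for } n\le 2q+3 .
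\end{equation}
The Atiyah--Hirzebruch spectral sequence shows that the cokernel of $\pi^s_{2q+1}(F\Gamma_q)\to H_{2q+1}(F\Gamma_q)$ is killed by $N_2$, the product of the orders of the stable stems in degrees $1,\dots,2q+1$. Thus $N=N_1N_2$ has the required property.

By Lemma \ref{lem:stokes}, the group $A$ now contains a nonzero multiple of the smooth curve $t\mapsto f_{X_t}|_{\Lambda^{\dec}}$, for each path. Let $V$ be the image of $\mathcal D_{q+1}$ in $(\Lambda^{\dec}_{q+1})^*$. It is spanned by the derivatives of these curves. Choose such curves $F_1,\dots,F_r$ in $A$, and times $t_i$, for which the vectors $F_i'(t_i)$ are a basis of $V$. The map
\[ (u_1,\dots,u_r)\mapsto\sum_i\big(F_i(t_i+u_i)-F_i(t_i)\big) \]
takes values in $A\cap V$ and is a local diffeomorphism to $V$ at $0$. So the group $A\cap V$ contains a neighborhood of $0$ in $V$, and equals $V$.
\end{proof}

It remains to prove that $\mathcal I\subset\mathcal D$. The first generator is classical. Thurston \cite{Th72} constructed a smooth family of transversely oriented codimension-one foliations of a closed oriented $3$-manifold with non-constant Godbillon--Vey number; details are in Brooks' appendix to \cite{Bo78}. Since $\beta_2(c_1^2)=1$ and $\beta_2(c_2)=0$, Lemma \ref{lem:cyl} gives
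\begin{equation}\label{eq:beta2}
\beta_2\in\mathcal D .
\end{equation}

\section{Twisted Disk Bundles}\label{sec:twist}

\subsection{Thurston's action on the disk}
Let $G=\SL_2(\R)$ and $K=\SO(2)$, and let $D$ be the unit disk. Choose a smooth function $g\ge0$ on $[0,1]$ with $g(r)=r$ near $0$ and $g=0$ near $1$. Let $\Phi_v$ be the flow of $g(r)\partial_r$. For a unit vector $e$ and $m\in G$, put
\[ m\cdot(re)=\Phi_{\log|me|}(r)\,\frac{me}{|me|}. \]
This is a smooth action of $G$ on $D$ that commutes with $\Phi$. Each element acts linearly near the origin, and $K$ acts by rotations. Where $g=0$, the action changes only the angle.

Fix a torsion-free cocompact lattice $\Gamma\subset G$, and set $\Sigma=\Gamma\backslash G/K$ and $S=\Gamma\backslash G$. The flat disk bundle
\[ X=\Gamma\backslash(G/K\times D)\to\Sigma \]
is a block of weight $2$. It is admissible because it retracts to a surface.

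The map $(m,r)\mapsto(mK,m\cdot re_1)$ identifies $S\times(0,1]$ with the complement of the zero section. On $S$ we have the Maurer--Cartan forms
\begin{equation}\label{eq:MC}
\begin{gathered}
m^{-1}dm=\begin{pmatrix}a&b_+\\ b_-&-a\end{pmatrix},\\
da=b_-\wedge b_+,\qquad db_\pm=\mp2a\wedge b_\pm .
\end{gathered}
\end{equation}
Since $d(me_1)=a\,me_1+b_-\,me_2$, the foliation of $X$ is defined by the forms $dr+ga$ and $b_-$.

\subsection{The fiber integral}
Let $P$ be a compact oriented foliated manifold, with Bott connection $\nabla_P$. Let $\theta$ be a $1$-form on $P$ that is closed along the leaves. Locally there is a function $v$ with $\theta=dv$ along the leaves.

The \emph{$\theta$-twisted} foliation of $P\times X$ has local first integrals $(t,\Phi_v(w))$, where $t$ is a local first integral on $P$ and $w$ is a $D$-valued one on $X$. It is well defined because $\Phi$ commutes with $G$. Over the collar of $X$ it is the product foliation.

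\begin{lemma}\label{lem:fiber}
There are a constant $\kappa\ne0$, depending only on $X$, and a Bott connection $\nabla$ for the $\theta$-twisted foliation such that
\[ \int_{P\times X}\varphi(\nabla)=\kappa\sum_{j\ge0}\ \sum\gamma_{j+2}(\varphi'')\int_P\varphi'(\nabla_P)\wedge(d\theta)^j . \]
Over the collar of $X$, the connection $\nabla$ is a product and does not depend on $\theta$.
\end{lemma}
\begin{proof}
The normal bundle maps onto that of $P$, compatibly with the partial connections. The kernel $\nu'$ is the tangent bundle along the disks. Any adapted connection $\nabla'$ on $\nu'$ extends to a Bott connection $\nabla$ inducing $\nabla_P$ on the quotient, and then
\[ \varphi(\nabla)=\sum\varphi'(\nabla_P)\wedge\varphi''(\nabla'). \]
We construct $\nabla'$ and integrate $\varphi''(\nabla')$ over $X$.

Put $\zeta=a+\theta$. For $r>0$, the foliation is defined by the conormal forms of $P$ together with $\omega_1=dr+g\zeta$ and $\omega_2=rb_-$. Set
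\[ \eta_1=g'\zeta,\qquad \eta_2=\frac gr\,\zeta-2a . \]
By \eqref{eq:MC},
\[ d\omega_1=-\eta_1\wedge\omega_1-\frac gr\,b_+\wedge\omega_2+g\,d\theta,\qquad
d\omega_2=-b_-\wedge\omega_1-\eta_2\wedge\omega_2 . \]
The form $d\theta$ lies in the conormal ideal of $P$, and $b_-$ is conormal. So for any function $\chi(r)$ the matrix
\[ \begin{pmatrix}\eta_1&(g/r)\,b_+\\ \chi b_-&\eta_2\end{pmatrix} \]
defines an adapted connection $\nabla'$, in the frame dual to $(\omega_1,\omega_2)$.

Take $\chi=1$ near $0$, with $\chi$ supported where $g(r)=r$. Near $r=0$ the matrix is $m^{-1}dm+\theta\cdot\mathrm{Id}$ in the frame $(me_1,me_2)$. This is the flat linear connection plus $\theta\cdot\mathrm{Id}$, so $\nabla'$ extends smoothly over the zero section. On the collar the matrix is $\operatorname{diag}(0,-2a)$. Adding a form $\rho(r)\,dr$ to $\eta_2$ there makes the connection a product, and changes no characteristic form.

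We claim that $\varphi''(\nabla')=\varphi''(d\eta_1,d\eta_2)$ for all $r>0$. Where $\chi=0$ this holds because the matrix is triangular. Where $g(r)=r$, equation \eqref{eq:MC} shows that the curvature is lower triangular, with diagonal entries $d\theta\pm(1-\chi)\,da$. Since $(da)^2=0$, a symmetric function of these entries does not depend on $\chi$. This proves the claim.

If $\varphi''$ has weight less than $2$, its fiber integral is zero by degree. Let it have weight $j+2$, and write $x=d\theta$ and $y=da$. Then
\begin{align*}
d\eta_1&=g''\,dr\wedge\zeta+g'(x+y),\\
d\eta_2&=(g/r)'\,dr\wedge\zeta+(g/r)(x+y)-2y .
\end{align*}
So the part of $\varphi''(d\eta_1,d\eta_2)$ containing $dr$ is $dr\wedge\zeta$ times the polynomial
\[ \frac1{x+y}\,\frac{\partial}{\partial r}\,\varphi''\big(g'(x+y),\ (g/r)(x+y)-2y\big). \]
Integration over $0<r<1$ gives $\zeta\wedge Q(x,y)$, where the polynomial $Q$ is determined by
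\[ (x+y)\,Q(x,y)=\varphi''(0,-2y)-\varphi''(x+y,x-y). \]
The first term on the right is divisible by $y^2$, and the second is even in $y$. Modulo $y^2$, the right side is therefore $-\varphi''(1,1)\,x^{j+2}$, and
\[ Q\equiv\varphi''(1,1)\,(-x^{j+1}+x^jy)\pmod{y^2}. \]
The only term of $\zeta\wedge Q$ of degree $3$ along $S$ is $\gamma_{j+2}(\varphi'')\,a\wedge da\wedge x^j$. This proves the formula with $\kappa=\pm\int_Sa\wedge da$. The constant is nonzero because $a\wedge b_-\wedge b_+$ is a volume form.
\end{proof}

Taking $P$ to be a point gives $f_X=\kappa\gamma_2$. Thus
\begin{equation}\label{eq:gamma2}
\gamma_2\in\mathcal R .
\end{equation}

\subsection{Two families of generators}
Let $DX=X\cup(-X)$ be the double of $X$, a flat $S^2$-bundle over $\Sigma$. Its normal bundle becomes a pullback from $\Sigma$ after adding a trivial line, so it is admissible.

Let $B$ be a closed oriented $(2d+1)$-manifold with an admissible foliation of codimension $d\ge0$, and let $\theta$ be a $1$-form closed along the leaves. Write $Y(s,s')$ for $B\times DX$, twisted by $s\theta$ on the first half and by $s'\theta$ on the second. This is a smooth family of admissible foliations of codimension $d+2$ in dimension $2d+5$.

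\begin{lemma}\label{lem:closed}
For $\varphi\in\Lambda_{d+3}$,
\[ \sigma_{Y(s,s')}(\varphi)=\kappa\sum_{j\ge1}(s^j-s'^j)\sum\gamma_{j+2}(\varphi'')\int_B\theta\wedge(d\theta)^{j-1}\wedge\varphi'(\nabla_B). \]
\end{lemma}
\begin{proof}
Exchanging the halves preserves the foliation of $Y(0,0)$ and reverses orientation, so $\sigma_{Y(0,0)}=0$. The cylinder from $Y(0,0)$ to $Y(s,s')$ is $P\times DX$ with $P=[0,1]\times B$. Its halves are twisted by forms $s(u)\theta$ and $s'(u)\theta$.

Apply Lemma \ref{lem:fiber} to each half, with $\nabla_P$ pulled back from $B$. The terms with $j=0$ vanish, and Stokes' theorem on $P$ evaluates the others. Lemma \ref{lem:cyl} now gives the formula.
\end{proof}

\begin{proposition}\label{prop:gamma}
For every $k\ge3$, both $\gamma_k$ and $\beta_1\gamma_k$ belong to $\mathcal D$.
\end{proposition}
\begin{proof}
The function $s\mapsto\sigma_{Y(s,0)}$ is a polynomial without constant term. Its values lie in the vector space $\mathcal D$ by Lemma \ref{lem:cyl}, so each of its coefficients does too.

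For $B=\R/\mathbb Z$ with a single leaf and $\theta=d\tau$, the polynomial is $\kappa s\gamma_3$. Hence $\gamma_3\in\mathcal D$.

Now let $d\ge1$, and suppose $GV(B)\neq0$. Take for $\theta$ a primitive of $c_1(\nabla_B)$. It is closed along the leaves, since $c_1(\nabla_B)$ lies in the conormal ideal. The integral in Lemma \ref{lem:closed} is then $\sigma_B(c_1^j\varphi')$. The coefficients of $s^{d+1}$ and $s^d$ are
\[ \kappa\,GV(B)\,\gamma_{d+3}\qquad\text{and}\qquad\kappa\,GV(B)\,\beta_1\gamma_{d+2}. \]
So $\gamma_{d+3}$ and $\beta_1\gamma_{d+2}$ lie in $\mathcal D$.

It remains to see that such a $B$ exists for every $d\ge1$. For $d=1$, take a member of Thurston's family. Since $\gamma_k(c_1^k)=2^k\ne0$, the manifolds $Y(s,0)$ above have nonzero Godbillon--Vey number for generic $s$. This gives the case $d=2$, and the step from $d$ to $d+2$.
\end{proof}

\section{A Variation in Codimension Two}\label{sec:two}

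One generator, $\beta_1\beta_2$, is still missing. It is detected by
\[ \psi=c_1(c_1^2-4c_2), \]
which satisfies $\gamma_3(\psi)=0$. Rasmussen's theorem \cite{Ras} says that the corresponding class varies. We need the variation to occur in a smooth family of admissible foliations, so we construct one.

\subsection{A form on the space of metrics}
The total space $Y$ of a flat oriented $S^2$-bundle over a closed oriented $3$-manifold $N$ is admissible. Indeed, the structure group reduces to $\SO(3)$ by Smale's theorem \cite{Sma}, so $\nu\oplus\R$ is pulled back from $N$.

We express $\sigma_Y(\psi)$ as an integral over $N$, in the spirit of \cite{Bo78}. Let $\mu$ be a smooth family of Riemannian metrics on $S^2$, parametrized by a manifold $U$. Foliate $U\times S^2$ by the sets $U\times\{x\}$. Let $\nabla^\mu$ be the Bott connection that restricts to the Levi-Civita connection on each sphere. Let $h^\mu$ be the connection form of its determinant with respect to the unit section, so that $dh^\mu=c_1(\nabla^\mu)$. Define
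\[ \Theta(\mu)=\int_{S^2}h^\mu\wedge(c_1^2-4c_2)(\nabla^\mu)\in\Omega^3(U). \]
This form is natural under maps of $U$. It does not change when a fixed orientation-preserving diffeomorphism is applied to the whole family. So a fiberwise metric on a flat bundle $Y\to N$ defines a $3$-form $\Theta$ on $N$, and \eqref{eq:sigma} gives
\begin{equation}\label{eq:Theta}
\sigma_Y(\psi)=\int_N\Theta .
\end{equation}

Identify $S^2$ with $\C\cup\{\infty\}$, and let $\mu_0$ be the round metric. Its orbit under $\mathrm{PSL}_2(\C)$ is a family of metrics parametrized by $\mathbb H^3$.

\begin{lemma}\label{lem:hyp}
For this family, $\Theta=C\cdot\mathrm{vol}_{\mathbb H^3}$ with $C\ne0$.
\end{lemma}
\begin{proof}
Invariance gives the formula for some $C$. To see that $C\ne0$, take a closed hyperbolic manifold $N=\Gamma'\backslash\mathbb H^3$, so that $Y=\Gamma'\backslash\mathrm{PSL}_2(\C)/\mathrm U(1)$.

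The forms \eqref{eq:MC} are now complex, and the foliation is $b_-=0$. The normal bundle is a complex line bundle with Bott connection $-2a$. Its curvature is $z=-2b_-\wedge b_+$, and $z^2=0$. For the underlying real bundle,
\[ c_1=z+\bar z=d(-2a-2\bar a),\qquad c_1^2-4c_2=(z-\bar z)^2=-2z\bar z . \]
So $\sigma_Y(\psi)$ is the integral of $4(a+\bar a)\wedge z\wedge\bar z$, which is a volume form on $Y$. Now apply \eqref{eq:Theta}.
\end{proof}

Next regard $S^2$ as the double of $D$, with coordinates $z$ and $1/\bar z$ on the two halves. Each function $g$ as in Section \ref{sec:twist} gives an action of $G$ on $S^2$. In this action the rotation $R_\alpha\in K$ acts by $z\mapsto e^{i\alpha}z$. Call a diffeomorphism \emph{radial} if it preserves each ray from $0$ and commutes with rotations.

We consider radial diffeomorphisms $\delta$ of two kinds, both commuting with $G$:
\begin{enumerate}
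\item[(i)] $\delta$ is $\Phi_s$ on one half and $\Phi_{s'}$ on the other;
\item[(ii)] $\delta$ is compactly supported in an open annulus about the equator on which $g=0$.
\end{enumerate}
Join the identity to $\delta$ by a path $\delta^\tau$, $0\le\tau\le1$, of the same kind and constant near its ends. Then $(mK,\tau)\mapsto m\delta^\tau\mu_0$ is a family of metrics parametrized by $\mathbb H^2\times[0,1]$.

\begin{lemma}\label{lem:zero}
For this family, $\Theta=w(\tau)\,d\tau\wedge\mathrm{area}_{\mathbb H^2}$ with $\int_0^1w=0$.
\end{lemma}
\begin{proof}
The shape of $\Theta$ follows from $G$-invariance. Let $Y_\delta$ be the flat bundle over $\Sigma\times S^1$ with holonomy $\Gamma$ on the first factor and $\delta$ on the second. By \eqref{eq:Theta},
\[ \sigma_{Y_\delta}(\psi)=\pm\,\mathrm{area}(\Sigma)\int_0^1w . \]
In particular, $\int w$ depends only on $\delta$.

In case (i), $Y_\delta$ is one of the manifolds of Lemma \ref{lem:closed} with $B=S^1$. Its functional is a multiple of $\gamma_3$, which vanishes on $\psi$.

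In case (ii), concatenation of paths shows that $\delta\mapsto\int w$ is a homomorphism to $\R$. Its domain is isomorphic to the group of compactly supported diffeomorphisms of $\R$. That group is perfect, so the homomorphism is zero.
\end{proof}

\subsection{Closing up a cone manifold}
We use the following facts about the figure-eight knot.
\begin{itemize}
\item For $0<\alpha<2\pi/3$, the sphere $S^3$ has a hyperbolic cone structure with cone angle $\alpha$ along the knot, depending smoothly on $\alpha$ \cite{HLM}.
\item By the $A$-polynomial of the knot \cite{CCGLS}, the longitude has trace $2\cos2\alpha-2\cos\alpha-2$. This is less than $-2$, so the longitude is a pure translation, of length $\ell=\ell(\alpha)>0$.
\item By the Schl\"afli formula \cite{CHK}, the volume satisfies $V'(\alpha)=-\ell(\alpha)/2<0$.
\end{itemize}
We normalize the holonomy so that the meridian acts on $S^2$ by $R_\alpha$ and the longitude by $\delta_0(z)=e^\ell z$.

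\begin{proposition}\label{prop:three}
The functional $\beta_1\beta_2$ belongs to $\mathcal D$.
\end{proposition}
\begin{proof}
We let $\alpha$ vary in a small interval about a fixed $\alpha_0$.

\emph{Factoring the longitude.} Fix one function $g_1$, with flow $\Phi$. Let $\delta_1$ be $\Phi_\ell$ on the half containing $0$, and $\Phi_{-\ell}$ on the other half. It agrees with $\delta_0$ near both poles. So $\delta_2=\delta_1^{-1}\delta_0$ is radial and supported in a compact annulus, which can be taken independent of $\alpha$. Choose $g_2$ supported so near $0$ that it vanishes on a neighborhood of this annulus. Then $\delta_1$ is of kind (i) for the action defined by $g_1$, and $\delta_2$ is of kind (ii) for the action defined by $g_2$.

\emph{Bounding the meridian.} Since $G$ is perfect, $R_{\alpha_0}$ is a product of commutators. Append the trivial product $[m_1,m_2][m_2,m_1]$, where $m_1,m_2$ generate a Zariski dense subgroup. The product-of-commutators map is a submersion at every tuple with discrete centralizer \cite[\S3.7]{Gol}. So there are a compact oriented surface $T$ with one boundary circle, and a smooth family of homomorphisms $\pi_1(T)\to G$ taking the boundary to $R_\alpha$.

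\emph{The flat bundle.} Take the following four pieces, with the indicated holonomy.
\begin{itemize}
\item The compact knot exterior $N_0$, with the holonomy of the cone structure.
\item For $i=1,2$, a copy $N_i$ of $T\times S^1$. The group $\pi_1(T)$ acts through the action of $G$ defined by $g_i$, and the circle acts by $\delta_i$.
\item The product $N_3$ of a pair of pants and a circle. The circle acts by $R_\alpha$, and the three boundary curves of the pants act by $\delta_1$, $\delta_2$ and $\delta_0=\delta_1\delta_2$.
\end{itemize}
For $i=0,1,2$, the torus $\partial N_i$ has holonomy $(R_\alpha,\delta_i)$. Glue it to the matching boundary torus of $N_3$. The result is a closed orientable $3$-manifold $N$, independent of $\alpha$, with a smooth family of flat $S^2$-bundles $Y_\alpha\to N$.

\emph{The fiberwise metric.} View $N_0$ as the cone manifold with its singular circle blown up to a torus. The developing map extends to the boundary, where it collapses meridians and takes values in the axis. Use it to pull back the family of Lemma \ref{lem:hyp}. Then $\int_{N_0}\Theta=\pm CV(\alpha)$, with a sign independent of $\alpha$.

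For $i=1,2$, choose an equivariant map from the universal cover of $T$ to $\mathbb H^2$ that sends the boundary line stabilized by $R_\alpha$ to the fixed point of $K$. Use it to pull back the family of Lemma \ref{lem:zero}. Then $\int_{N_i}\Theta=0$.

On each of the three tori, the metrics so chosen are rotation invariant and do not depend on the $R_\alpha$-circle. Rotation invariant metrics form a convex set preserved by radial diffeomorphisms. So the metrics extend over $N_3$ as a family depending only on the point of the pants. As the pants are two-dimensional, $\Theta=0$ on $N_3$.

Reparametrizing collars makes the four families fit together smoothly, without changing the integrals. By \eqref{eq:Theta},
\[ \sigma_{Y_\alpha}(\psi)=\pm CV(\alpha), \]
which is not constant.

By Lemma \ref{lem:cyl}, some element of $\mathcal D\cap\mathcal I_3$ is therefore nonzero on $\psi$. This space also contains $\gamma_3$, which vanishes on $\psi$. Since $\mathcal I_3$ is two-dimensional, $\mathcal I_3\subset\mathcal D$. In particular, $\beta_1\beta_2\in\mathcal D$.
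\end{proof}

\section{Foliated Spheres}

\subsection{Dimension \texorpdfstring{$2q+1$}{2q+1}}
\begin{theorem}\label{thm:lowest}
We have $\mathcal I\subset\mathcal D$. Consequently, every linear functional on $H^{2q+1}(W_q)$ is the list of secondary numbers of a framed Haefliger structure on $S^{2q+1}$.
\end{theorem}
\begin{proof}
Let $\mathcal G=\{\beta_2,\gamma_3,\gamma_4,\dots\}$. By \eqref{eq:beta2} and Propositions \ref{prop:gamma} and \ref{prop:three}, both $f$ and $\beta_1f$ lie in $\mathcal D$ for each $f\in\mathcal G$. By \eqref{eq:gamma2}, the algebra $\mathcal R$ also contains $\beta_1^2=\gamma_2-2\beta_2$.

According to \eqref{eq:ideal}, the ideal $\mathcal I$ is spanned by the monomials in $\beta_1$ and $\mathcal G$ that have at least one factor $f\in\mathcal G$. Such a monomial is $f$ or $\beta_1f$, multiplied by a monomial in $\beta_1^2$ and $\mathcal G$. It lies in $\mathcal D$, because $\mathcal D$ is an ideal of $\mathcal R$.

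Finally, $\mathcal I_{q+1}$ restricts onto the dual of $\Lambda^{\dec}_{q+1}\cong H^{2q+1}(W_q)$. Proposition \ref{prop:sphere} completes the proof.
\end{proof}

\begin{corollary}
Let $q\ge2$, and let $M$ be a closed connected parallelizable $(2q+1)$-manifold. Every linear functional on $H^{2q+1}(W_q)$ is the list of secondary numbers of a framed regular foliation of $M$.
\end{corollary}
\begin{proof}
Pull back a structure on $S^{2q+1}$ by a map of degree one. Its normal bundle is trivial, so it embeds in $TM$. By Thurston \cite{Th74b}, a Haefliger structure of codimension at least two whose normal bundle embeds in $TM$ is concordant to a foliation. Carry the framing along the concordance.
\end{proof}

\subsection{Higher dimensions}
Call a Vey basis element $y_{i_1}\cdots y_{i_s}c_J$ \emph{variable} if $i_1+|J|=q+1$, and call $\{i_2,\dots,i_s\}$ its \emph{tail}. The argument below is Hurder's \cite{Hu81,Hu85}, applied to the larger supply of classes in Theorem \ref{thm:lowest}.

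\begin{theorem}\label{thm:tails}
Let $q\ge3$ and $n>2q$. Assign arbitrary real numbers to the variable Vey elements of degree $n$ whose tails consist of even integers at most $(q+2)/2$. Assign zero to the other Vey elements of degree $n$. These are the secondary numbers of a framed Haefliger structure on $S^n$.

If all even integers at most $q-1$ are allowed in the tails, the same holds on a disjoint union of products of spheres.
\end{theorem}
\begin{proof}
Let $i\le q-1$ be even. The Pontryagin class $p_{i/2}$ is nonzero on $\pi_{2i}(B\SO(q))$. So there is a map $\tau_i\colon S^{2i-1}\to\SO(q)$ on which the transgression of $c_i$ has a nonzero integral $\epsilon_i$.

Given a framed structure on a closed oriented manifold $Z$, pull it back to $S^{2i-1}\times Z$ and change the framing by $\tau_i$. Call the result $\tau_iZ$. Up to exact forms, this adds to $y_i$ a form on $S^{2i-1}$ of integral $\pm\epsilon_i$, and leaves the other $y_k$ unchanged.

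Consider a monomial $y_Ic_J$ with $k+|J|\ge q+1$ for all $k\in I$. It is closed, and remains closed when indices are deleted from $I$. So the exact forms do not contribute, and
\[ \int_{\tau_iZ}y_Ic_J=\begin{cases}\pm\epsilon_i\displaystyle\int_Zy_{I\setminus\{i\}}c_J,& i\in I,\\[4pt] 0,& i\notin I.\end{cases} \]

Suppose that $Z=S^m$ and $i\le(q+2)/2$. By Theorem \ref{thm:MT}, the classifying map of $\tau_iZ$ is null-homotopic on $S^{2i-1}\times\{*\}$. It therefore factors up to homotopy through
\[ (S^{2i-1}\times S^m)/(S^{2i-1}\times\{*\})\simeq S^m\vee S^{m+2i-1}. \]
The second summand is a framed sphere with the same characteristic numbers as $\tau_iZ$.

Now fix an allowed tail $I'$. Apply these operations, one for each $i\in I'$, to a framed structure on $S^{2q+1}$. A Vey element $y_Ic_J$ of the resulting degree integrates to zero unless $I\supset I'$. If $I\supset I'$, then $y_{I\setminus I'}c_J$ has degree $2q+1$. This forces $I\setminus I'=\{k\}$ with $k+|J|=q+1$, so $k$ is the least element of $I$.

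Thus only the variable elements with tail $I'$ survive. Their integrals are fixed nonzero multiples of the integrals of distinct basis elements $y_kc_J$ over $S^{2q+1}$. These can be prescribed by Theorem \ref{thm:lowest}. Summing over the tails proves both statements.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:onto}]
The first statement is Theorem \ref{thm:lowest}. A Vey element of even degree has at least two factors $y_i$, so its degree is at least $2q+4$. Equality holds exactly for the $p(q)$ elements $y_1y_2c_J$ with $|J|=q$. These are variable with tail $\{2\}$, so Theorem \ref{thm:tails} applies when $q\ge3$.
\end{proof}

\subsection{Surgeries to the sphere}
\begin{proof}[Proof of Theorem \ref{thm:main}]
For (1), the secondary numbers of $\F$ are a linear functional on $H^{2q+1}(W_q)$ if $\F$ is framed, and on $H^{2q+1}(WO_q)$ otherwise. In the second case the functional extends to $H^{2q+1}(W_q)$ by \eqref{eq:WO}. Theorem \ref{thm:onto} realizes it on the sphere. Part (2) follows in the same way from the second statement of that theorem.

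For (3), let $h\colon M\to F\Gamma_q$ classify $\F$, and choose a stable framing of $M$. In the framed bordism group of $F\Gamma_q$, the difference $[M,h]-[M,\mathrm{const}]$ lies in the reduced summand $\pi_n^s(F\Gamma_q)$. By \eqref{eq:Freud}, it is represented by a map $h'\colon S^n\to F\Gamma_q$.

The Pontryagin and Stiefel--Whitney numbers of $M$ vanish, so $M$ bounds an oriented manifold \cite{Wal}. We use this manifold to cap off $(M,\mathrm{const})$. The result is an oriented cobordism from $(M,h)$ to $(S^n,h')$ over $F\Gamma_q$, which we make connected by interior connected sums.

This cobordism has a handle decomposition with no handles of index $0$ or $n+1$. Each handle gives the trace of a surgery, and the map to $F\Gamma_q$ equips that trace with a framed Haefliger structure. These are the required surgeries.
\end{proof}

\begin{remark}
Our methods do not decide the non-triviality of the rigid Vey elements, those with $i_1+|J|>q+1$. Nor do they treat variable elements with an odd index in the tail. Such classes can first occur in degrees $2q+3$ and $2q+6$ respectively. They are the reason that Theorem \ref{thm:onto} is stated only in degrees $2q+1$ and $2q+4$.
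\end{remark}

\end{document}
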